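\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dom}{\mathfrak{D}}
\newcommand{\df}{\coloneqq}
\newcommand{\eps}{\epsilon}
\newcommand{\cob}{\hat\delta}
\newcommand{\ex}[1]{\mu^{(p)}_{#1,\mathrm{ex}}}
\newcommand{\tot}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{Dist}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\pr}{pr}
\allowdisplaybreaks

\begin{document}

\title[Curvature-free bounds for the Hodge Laplacian]{Curvature-free lower bounds for the eigenvalues of the Hodge Laplacian on manifolds and non-convex domains}
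\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smallest positive eigenvalue of the Hodge Laplacian of a closed Riemannian manifold is bounded below, in every degree, in terms of the dimension, the injectivity radius and the volume alone. No curvature bound of any kind is assumed. This extends to differential forms a theorem of Croke for functions. The same estimate holds for arbitrary smooth domains with absolute boundary conditions, once the normal injectivity radius of the boundary is taken into account. For injectivity radius one and large volume $v$, the bound has the form $\exp(-v^{1+o(1)})$, which is optimal in all the intermediate degrees. We also give two-sided bounds of Weyl order for all the eigenvalues. The proofs use integral geometry to control the volume of small balls, and a quantitative version of Alexander--Spanier cohomology to construct Thom forms of the diagonal with pointwise bounds at every scale.
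\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Delta^{(p)}=d\delta+\delta d$ be the Hodge Laplacian on the $p$-forms of a compact Riemannian $n$-manifold. Its kernel is determined by the topology, while its smallest positive eigenvalue measures how large the primitive of an exact form may have to be. The problem of bounding this eigenvalue from below by geometric quantities goes back to Cheeger~\cite{Che70} and appears as Problem~79 in Yau's list~\cite{Yau82}. For functions there are two classical answers that make no reference to curvature. One is Cheeger's inequality. The other follows from the isoperimetric inequalities of Croke~\cite{Cro80}: a lower bound on the injectivity radius and an upper bound on the volume force a spectral gap.

For forms of higher degree, the known general estimates involve curvature. Colbois and Courtois~\cite{CC90} obtained a non-explicit gap from two-sided bounds on the sectional curvature, together with bounds on the diameter and the injectivity radius. Chanillo and Treves~\cite{CT97} introduced a \v{C}ech--de~Rham method to make it explicit. Mantuano~\cite{Man08} corrected a combinatorial lemma used there, and obtained a bound that is exponentially small in the volume, again assuming bounded sectional curvature and injectivity radius. Very recently, Lott's conjecture~\cite{Lot04} that a lower sectional curvature bound suffices for non-collapsed manifolds of bounded diameter was proved in~\cite{SC26}. For $1$-forms, a lower Ricci bound suffices in that setting~\cite{Hon26,PI26}. The Cheeger-like inequality of Boulanger and Courtois~\cite{BC22} also depends on curvature bounds, and they show that these cannot be dropped from it.

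For Euclidean domains, the role of curvature is usually played by convexity~\cite{GS04,Sav11}. Chakradhar and Nicolle-Guerini~\cite{CN25} study convex domains with spherical holes. They show that the distance between the boundary components, the \emph{contact radius}, must enter any lower bound. When there are several holes, their estimate for the first eigenvalue requires a hypothesis on the arrangement of the holes.

In this article, we show that Croke's theorem holds for forms of every degree, on closed manifolds and on arbitrary smooth domains.

Let $(M^n,g)$ be a complete connected Riemannian manifold without boundary, $n\ge2$. By a \emph{domain} we mean the interior $\dom$ of a non-empty compact $n$-dimensional submanifold with smooth, possibly empty, boundary. Write $E^s$ for the closed $s$-neighbourhood of a set $E\subset M$. We call $R>0$ an \emph{admissible radius} for $\dom$ if
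\begin{enumerate}
\item[(a)] the injectivity radius of $M$ is at least $R$ at every point of $\dom^R$, and
\item[(b)] the normal exponential map embeds $\partial\dom\times(-R,R)$ in $M$.
\end{enumerate}
The \emph{normalised volume} is
\[
v\df\frac{\vol(\dom^R)}{R^n}.
\]
For a closed manifold $\dom=M$, one may take for $R$ the injectivity radius, and then $v=\vol(M)/R^n$.

\medskip\noindent
\textbf{Notation.} The letter $K$ stands for a positive constant that depends only on $n$, and $\Lambda$ for a quantity of the form
\[
\Lambda=\exp\Big(K\,v\,\log^{n(n+2)}(2+v)\Big).
\]
Both may change from one occurrence to the next. We write $|xy|$ for the distance in $M$, and $\ex{k}$ for the $k^{\text{th}}$ eigenvalue on exact $p$-forms with absolute boundary conditions.

\medskip
The main result is the following.

\begin{thm}\label{thm:main}
Let $R$ be an admissible radius for a domain $\dom$. Then, for every $p\in\{1,\dots,n\}$,
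\[
\ex{1}(\dom)\ \ge\ \frac1{R^2}\exp\Big(-K\,v\,\log^{n(n+2)}(2+v)\Big).
\]
In particular, closed $n$-manifolds with injectivity radius bounded below and volume bounded above have a uniform spectral gap in all degrees.
\end{thm}

\begin{remark}
Every positive eigenvalue, for absolute or relative boundary conditions, is an exact absolute eigenvalue in some degree, on $\dom$ or on its orientation cover. So the theorem bounds the whole positive spectrum. To our knowledge, no such bound, explicit or not, was previously available even for coexact $1$-forms on closed $3$-manifolds.
\end{remark}

\begin{remark}
In $\RR^n$ only condition~(b) is relevant. For example, take a convex domain of diameter $D$ with principal curvatures at most $1/R$. Remove any number of balls of radii at least $R$, at distance at least $2R$ from one another and from the outer boundary. Then $R$ is admissible and $v\le K(D/R)^n$, however the holes are arranged. The price of this generality is an exponential dependence on $D/R$, whereas the bounds stated in~\cite{CN25} are polynomial for a fixed number of holes.
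\end{remark}

For functions on closed manifolds, Croke's bound is polynomial in $v$. In the intermediate degrees an exponential is unavoidable.

\begin{thm}\label{thm:small}
Let $n\ge3$. There are metrics $(g_L)_{L\ge1}$ on the $n$-torus, with injectivity radius at least $1/K$, sectional curvature in $[-2,2]$ and volume proportional to $L$, such that
\[
\ex{1}(g_L)\le Ke^{-4L},\qquad\forall\,p\in\{2,\dots,n-1\}.
\]
\end{thm}

This phenomenon is known: Rudd~\cite{Rud21} found it among hyperbolic $3$-manifolds. We include an elementary example because it covers all dimensions and degrees. Together, the two theorems show that for $2\le p\le n-1$ the infimum of $R^2\ex{1}$, over all closed $n$-manifolds of normalised volume at most $v$, is $\exp(-v^{1+o(1)})$ as $v\to\infty$. Thus discarding every curvature assumption costs at most a logarithmic factor in the exponent. We do not know whether such a factor is needed.

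Next, we estimate all the eigenvalues from both sides, with the order of growth given by Weyl's law. Earlier upper bounds for forms, such as those of~\cite{Dod82,Lot18,BM26}, also assume curvature bounds.

\begin{thm}\label{thm:weyl}
Let $R$ be an admissible radius for a domain $\dom$. Then, for every $p\in\{1,\dots,n\}$ and $k\ge1$,
\[
\Lambda^{-1}\,\frac{k^{2/n}}{R^2}\ \le\ \ex{k}(\dom)\ \le\ \Lambda\,\frac{k^{2/n}}{R^2}.
\]
\end{thm}

Theorem~\ref{thm:main} follows from an inequality modelled on the Gauss linking integral.

\begin{thm}\label{thm:link}
Let $M$ be oriented, $R$ be admissible for $\dom$, and $p\in\{1,\dots,n\}$. Let $\alpha$ be a smooth $(p-1)$-form on $\overline\dom$. Let $\eta=d\xi$, where $\xi$ is a smooth $(n-p)$-form on $\overline\dom$ whose pullback to $\partial\dom$ vanishes. Then
\[
\left|\int_\dom\eta\wedge\alpha\right|\le\Lambda\int_\dom\int_\dom\frac{|\eta(x)|\,|d\alpha(y)|}{\min\{R,|xy|\}^{n-1}}\,dx\,dy .
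\]
\end{thm}

Without curvature bounds, the Bochner formula gives no information, and there are no charts of controlled distortion in which to solve $d\theta=\omega$. Hence the local estimates from which the gluing arguments of~\cite{CT97,Man08,CN25} start are unavailable. We use only two properties of small balls. They are contractible, and their volume obeys the following estimate.

\begin{prop}\label{prop:vol}
Suppose that the injectivity radius is at least $2R$ at every point of a ball $B(o,R)$. Then
\[
\frac{\vol B(o,r)}{r^n}\le K\,\frac{\vol B(o,R)}{R^n},\qquad\forall\,r\in(0,R].
\]
\end{prop}

Under an upper bound on the sectional curvature, an inequality of this kind follows from the G\"unther--Bishop comparison theorem; see~\cite{Kok19}. Letting $r\to0$ recovers, with a non-explicit constant, Croke's lower bound for the volume of balls~\cite{Cro80}.

Several ideas in the proofs have earlier sources. The use of Santal\'o's formula for curvature-free estimates is due to Berger and Croke. Semmes~\cite{Sem96} showed, for functions, that local contractibility and two-sided volume bounds lead to a kernel of size $|xy|^{1-n}$. Whitney forms and the passage to a finite linear system appear in~\cite{CT97,Man08}. To keep that system almost linear in $v$, we use the random partitions of Miller, Peng and Xu~\cite{MPX13}.

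The plan of the article is the following. Section~\ref{sec:prelim} recalls the eigenvalue problem and fixes our conventions for cochains. Section~\ref{sec:vol} contains the proof of Proposition~\ref{prop:vol}, and Section~\ref{sec:main} the proofs of Theorems~\ref{thm:link} and~\ref{thm:main}. The examples of Theorem~\ref{thm:small} are constructed in Section~\ref{sec:small}, and Theorem~\ref{thm:weyl} is proved in Section~\ref{sec:higher}. A combinatorial lemma is deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}

All our bounds are scale invariant, so we take the admissible radius to be $1$. We put $Y\df\overline\dom$.

\medskip\noindent
\textbf{Absolute eigenvalue problem.} This is the problem $\Delta^{(p)}\omega=\mu\omega$ with $i_\nu\omega=0$ and $i_\nu d\omega=0$ on $\partial\dom$, where $\nu$ is the unit normal. The exact $p$-spectrum coincides with the coexact $(p-1)$-spectrum. By~\cite[Proposition~3.1]{Dod82},
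\begin{equation}\label{eq:minmax}
\ex{k}(\dom)=\inf_{V_k}\ \sup\left\{\frac{\|\omega\|_{L^2}^2}{\|\theta\|_{L^2}^2}:\ 0\ne\omega\in V_k,\ d\theta=\omega\right\},
\end{equation}
where $V_k$ runs over the $k$-dimensional spaces of exact $p$-forms, with no boundary condition.

Passing to the orientation cover preserves admissibility, doubles $v$ and does not increase $\ex{k}$. For the lower bounds we therefore assume that $M$ is oriented. Call a form \emph{relatively exact} if it equals $d\xi$ for a smooth $\xi$ whose pullback to $\partial\dom$ vanishes. Let $\mathcal E_k$ be the span of the first $k$ coexact eigenforms of degree $p-1$. Each $\alpha\in\mathcal E_k$ equals $\delta\beta$ for some $\beta$ with $i_\nu\beta=0$. Hence
\begin{equation}\label{eq:Ek}
\star\alpha\text{ is relatively exact, and }\ \|d\alpha\|_{L^2}^2\le\ex{k}\,\|\alpha\|_{L^2}^2,\qquad\forall\,\alpha\in\mathcal E_k .
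\end{equation}

\medskip\noindent
\textbf{Local contractibility.} Let $h$ be the signed distance to $\partial\dom$, positive in $\dom$, with $h\equiv+\infty$ if the boundary is empty. Put $\dom_a\df\{h>a\}$. By~(b), $h$ is the normal coordinate on the collar $\{|h|<1\}$.

\begin{lem}\label{lem:contr}
For $x\in Y$ and $0<a<r<\frac13$, the inclusion of $B(x,r)\cap\dom_a$ in $B(x,3r)\cap\dom_a$ is null-homotopic.
\end{lem}

\begin{proof}
On $B(x,r)$ we have $h>-r$. Move each point of this ball with $h<r$ along its normal geodesic until $h=r$, and leave the other points fixed. Points travel less than $2r$, and $h$ does not decrease. So the inclusion is homotopic to the restriction of a map $B(x,r)\to B(x,3r)\cap\dom_a$. The ball $B(x,r)$ is contractible by~(a).
\end{proof}

\noindent
\textbf{Cochains at a given scale.} We use Alexander--Spanier cochains; see~\cite{Spa66} for the algebraic topology below. A \emph{$k$-cochain at scale $s$} is an alternating real function $c$ on the tuples $\sigma=(x_0,\dots,x_k)\in Y^{k+1}$ of diameter at most $s$. Its norm $\|c\|$ is the supremum norm, and its coboundary is
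\[
\cob c(x_0,\dots,x_{k+1})\df\sum_i(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_{k+1}).
\]
We restrict cochains to smaller scales without changing the notation. We say that $c$ is \emph{supported in $E$} if it vanishes on every tuple with an entry outside $E$. The antisymmetrisation $\Alt$ turns an arbitrary function of tuples into a cochain, and commutes with $\cob$.

Let $c$ be a $k$-cocycle at scale $s$, supported in a compact set $E\subset\dom_s$. Consider the singular simplices of $M$ that lie in some open ball of radius $s/2$; these suffice to compute cohomology. Evaluating $c$ on their vertices, with the value $0$ if a vertex is outside $E$, gives a singular cocycle $c^\sharp$, and thus a class in $H^k(M,M\setminus E)$. If $k=n$, we denote by $\tot c$ the value of this class on the orientation class. This number is unchanged by restriction of the scale, so it is defined for every $n$-cocycle with compact support in $\dom$. It vanishes on coboundaries of compactly supported cochains, and it is an integer if $c$ is integer valued.

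Conversely, let $\sigma=(x_0,\dots,x_k)$, $k\le n+1$, have diameter at most $S<1/(n+1)$. The geodesic simplex $[\sigma]$ is defined inductively as the geodesic cone with apex $x_k$ over $[x_0,\dots,x_{k-1}]$. It lies within $kS$ of $x_k$, and the construction commutes with taking faces. For a singular cochain $\beta$, put
\[
\beta^\flat\df\Alt\big(\sigma\mapsto\beta([\sigma])\big).
\]
This operation commutes with coboundaries. If $\beta$ is a cocycle representing the positive generator of $H^n(M,M\setminus\{y\})$, with $h(y)>(n+1)S$, then
\begin{equation}\label{eq:flat}
\tot{\beta^\flat}=1.
\end{equation}
Indeed, replacing a small singular simplex by the antisymmetrised geodesic simplex on its vertices is a chain map. A chain homotopy to the identity is built one dimension at a time inside contractible balls, of radius at most $K$ times the diameter of the simplex. Applying it to a fine triangulation of a neighbourhood of $y$ gives~\eqref{eq:flat}.

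\medskip\noindent
\textbf{Whitney forms.} Let $\{\varphi_a\}$ be a finite smooth partition of unity on $Y$, indexed by points $a\in Y$, with $\varphi_a$ supported in $B(a,2\eps)$. For a $k$-cochain $c$ at scale $8\eps$, set
\[
Wc\df\sum_{\sigma=(a_0,\dots,a_k)}c(\sigma)\,\varphi_\sigma,\qquad\varphi_\sigma\df\varphi_{a_0}\,d\varphi_{a_1}\wedge\dots\wedge d\varphi_{a_k}.
\]
Only tuples of diameter at most $4\eps$ contribute. From $\sum\varphi_a=1$ and $\sum d\varphi_a=0$ we get $dW=W\cob$. If $c$ is an $n$-cocycle with compact support in $\dom_{8\eps}$, then
\begin{equation}\label{eq:whitney}
\int_YWc=\tot c.
\end{equation}
To see this, send a smooth singular simplex $\Sigma$ in $Y$ of diameter at most $\eps$ either to its tuple of vertices or to $\sum_\sigma(\int_\Sigma\varphi_\sigma)\,\sigma$. These are two augmentation-preserving chain maps with values in oriented chains of tuples. Both are carried by the acyclic complex of all tuples in $Y\cap\Sigma^{2\eps}$. They are homotopic by the acyclic carrier theorem, and evaluation on a fine triangulation of $Y$ gives~\eqref{eq:whitney}.

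\section{Upper bounds for the volume of small balls}\label{sec:vol}

In this section, we prove Proposition~\ref{prop:vol}. The starting point is that a minimising geodesic, developed into the plane about $o$, subtends an angle of at most $\pi$. Averaging over all geodesics gives a linear inequality between the volumes at different scales. Up to an error caused by the finite radius, it is an equality in $\RR^n$, and a maximum principle then yields the Euclidean exponent.

\medskip\noindent
\textbf{Proof of Proposition~\ref{prop:vol}.} Rescale so that the ball is $B=B(o,1)$, and let $\rho$ be the distance from $o$. A \emph{chord} is a maximal oriented unit speed geodesic segment in $B$. A closed segment of length $2$ in $B$ would be minimising, although its endpoints are less than $2$ apart. So every chord has length at most $2$, is minimising, and has both ends on $\partial B$. By Santal\'o's formula (see~\cite{Cro80}), there is a measure $\mathfrak m$ on the chords, of total mass $K\vol_{n-1}(\partial B)$, such that
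\[
\int_{SB}F=\int\Big(\int F(\dot\gamma(t))\,dt\Big)\,d\mathfrak m(\gamma)
\]
for every measurable $F\ge0$ on the unit tangent bundle $SB$. The same holds for $B(o,r)$, $r<1$. Apply both formulas to the function which on $SB(o,r)$ is the inverse length of the corresponding chord of $B(o,r)$, and which vanishes elsewhere. This gives
\begin{equation}\label{eq:hit}
\mathfrak m\{\gamma:\gamma\text{ meets }B(o,r)\}\le K\vol_{n-1}(\partial B(o,r)).
\end{equation}

\medskip\noindent
\textbf{Step 1: An inequality along one chord.} Almost every chord $\gamma$ avoids $o$. Let $\vartheta\in[0,\pi]$ be the angle between $\dot\gamma$ and $\nabla\rho$, so that $\dot\rho=\cos\vartheta$. The plane curve with polar coordinates $\big(\rho(t),\int^t\rho^{-1}\sin\vartheta\big)$ has unit speed and avoids the origin. If its polar angle increased by $\pi$ between times $t_1$ and $t_2$, we would have
\[
t_2-t_1>\rho(t_1)+\rho(t_2)\ge|\gamma(t_1)\gamma(t_2)|,
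\]
contradicting minimality. Hence $\int\rho^{-1}\sin\vartheta\,dt\le\pi$.

Suppose that $\gamma$ meets $B(o,r)$. On its first and last arcs in $\{\rho>r\}$, the function $\arccos(r/\rho)$ runs between $0$ and $\arccos r$. Therefore
\[
\int_{\{\rho>r\}}\frac{r\,|\cos\vartheta|}{\rho\sqrt{\rho^2-r^2}}\,dt\ge2\arccos r\ge\pi-\pi r .
\]
Combining the two inequalities, we obtain
\begin{equation}\label{eq:chord}
\int_{\{\rho<r\}}\frac{\sin\vartheta}{\rho}\,dt\le\int_{\{\rho>r\}}\frac1\rho\left(\frac{r\,|\cos\vartheta|}{\sqrt{\rho^2-r^2}}-\sin\vartheta\right)_{\!+}dt+\pi r .
\end{equation}
For a chord that misses $B(o,r)$, this holds trivially without the last term.

\medskip\noindent
\textbf{Step 2: Averaging.} With $\vartheta$ the polar angle on the unit sphere $\mathbb S^{n-1}$, put
\[
A(r)\df\int_{B(o,r)}\frac{1}{\rho},\qquad\kappa_0\df\int_{\mathbb S^{n-1}}\sin\vartheta,\qquad\kappa(u)\df\int_{\mathbb S^{n-1}}\left(\frac{|\cos\vartheta|}{\sqrt{u^2-1}}-\sin\vartheta\right)_{\!+}.
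\]
The function $\kappa$ is continuous on $(1,\infty)$ and decreases strictly to $0$. Also, $\vol_{n-1}(\partial B(o,r))=rA'(r)$. Integrating~\eqref{eq:chord} and using~\eqref{eq:hit}, we find
\begin{equation}\label{eq:renewal}
\kappa_0A(r)\le\int_r^1\kappa(t/r)\,A'(t)\,dt+Kr^2A'(r).
\end{equation}
Along a complete line in $\RR^n$ at distance $b>0$ from the origin, $\sin\vartheta=b/\rho$ and $\int\rho^{-1}\sin\vartheta\,dt=\pi$. The bracket in~\eqref{eq:chord} then has the sign of $r-b$. So for lines, \eqref{eq:chord} without its last term is an equality. Integrating over all lines gives
\begin{equation}\label{eq:euclid}
\kappa_0=(n-1)\int_1^\infty\kappa(u)\,u^{n-2}\,du=\int_1^\infty(u^{n-1}-1)\,(-d\kappa(u)).
\end{equation}

\medskip\noindent
\textbf{Step 3: The maximum principle.} Let $w(t)\df1-\frac12\sqrt t$ and $F(t)\df A(t)/(t^{n-1}w(t))$. Since the metric is smooth, $A(t)/t^{n-1}$ is a positive constant plus $O(t^2)$ as $t\to0$. Hence $F(t)>F(0+)$ for small $t$, and $F$ attains its maximum on $(0,1]$ at some point $r$. We claim that $r\ge1/K$.

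We may assume that $r<\frac18$. Then $F'(r)=0$, which gives $rA'(r)\le(n-1)A(r)$. Put $G(u)\df A(\min\{ru,1\})/A(r)$. By maximality, $G(u)\le u^{n-1}$ for all $u\ge1$. For $u\in[4,8]$ we have the better bound
\[
G(u)\le u^{n-1}\frac{w(ru)}{w(r)}\le u^{n-1}-\tfrac12\sqrt r .
\]
Divide~\eqref{eq:renewal} by $A(r)$, and use Tonelli's theorem and~\eqref{eq:euclid}:
\[
\kappa_0\le\int_1^\infty(G(u)-1)\,(-d\kappa(u))+Kr\le\kappa_0-\tfrac12\sqrt r\,\big(\kappa(4)-\kappa(8)\big)+Kr .
\]
This proves the claim.

It follows that $A(t)\le Kt^{n-1}A(1)$ for all $t\le1$. Moreover, $A(1)\le A(t)+\vol(B)/t$. Choosing $t$ so that $Kt^{n-1}=\frac12$, we get $A(1)\le K\vol(B)$. Finally,
\[
\vol B(o,t)\le tA(t)\le Kt^n\vol(B),\qquad\forall\,t\in(0,1],
\]
as required. \qed

\medskip
We return to a domain with admissible radius $1$. The proposition and its limit as $r\to0$ give
\begin{equation}\label{eq:ahlfors}
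K^{-1}r^n\le\vol B(x,r)\le Kvr^n,\qquad\forall\,x\in Y,\ r\le\tfrac12 .
\end{equation}
In particular $v\ge1/K$, so constants and powers of $v$ may be absorbed in $\Lambda$. Since $\vol(Y)\le v$, the bound $\vol(Y\cap B(x,r))\le Kvr^n$ holds for all $r>0$. Comparing the volumes of disjoint balls, we see that an $s$-separated set $X\subset Y$ satisfies
\begin{equation}\label{eq:count}
\#\big(X\cap B(x,r)\big)\le Kv\,(r/s)^n,\qquad\#X\le Kv\,s^{-n},\qquad\forall\,x\in Y,\ s\le r\le\tfrac14 .
\end{equation}

\section{Lower bounds for the smallest positive eigenvalue}\label{sec:main}

In this section, we prove Theorems~\ref{thm:link} and~\ref{thm:main}. Here is an outline. At each dyadic scale $r$ we construct a closed $n$-form on $Y\times Y$ that is dual to the diagonal, is supported within $Kr$ of it, and has size at most $\Lambda r^{-n}$. The forms at consecutive scales differ by the differential of a form of size at most $\Lambda r^{1-n}$, and these differences add up to the kernel of Theorem~\ref{thm:link}. We have no control on the derivatives of the contractions in Lemma~\ref{lem:contr}. They serve only to show that certain finite linear systems with integer coefficients are solvable, after which Cramer's rule provides a bounded solution.

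The last step is the content of the next lemma, which is proved in the Appendix.

\begin{lem}\label{lem:cramer}
Let $E\subset Y$. Suppose that $Y\cap E^S$ is covered by $N$ closed balls of radius $s$ centred in $Y$, and that $S\ge40s\log(4N)$.
\begin{enumerate}
\item Let $b$ be a cochain of degree at most $n-1$ at scale $S$, supported in $E$. Then there is a cochain $b'$ at scale $s$, supported in $E^S$, with $\cob b'=\cob b$ and $\|b'\|\le e^{KN}\|\cob b\|$. The last norm is taken at scale $S$.
\item Suppose that $E^S\subset\dom$, and that some $n$-cocycle $c$ at scale $S$, supported in $E$, has $\tot c\neq0$. Then there is an $n$-cocycle $c'$ at scale $s$, supported in $E^S$, with $\tot{c'}=1$ and $\|c'\|\le e^{KN}$.
\end{enumerate}
\end{lem}

Put $r_0\df6^{-n-4}$, and let $\ell\ge2$. By~\eqref{eq:count}, there is an integer $N\le Kv\ell^{n(n+2)}$ with the following two properties. For $x\in Y$ and $r\le r_0$, the set $Y\cap B(x,6^{n+3}r)$ is covered by $N$ closed balls of radius $r\ell^{-n-2}$ centred in $Y$. Also, $Y$ itself is covered by $N$ such balls of radius $r_0/\ell$. We fix $\ell\df K\log(2+v)$, with $K$ so large that
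\begin{equation}\label{eq:ell}
\ell\ge320\,n\log(4N).
\end{equation}
Then $e^{KN}\le\Lambda$.

Let $r\le r_0$, and let $\sigma$ be a tuple in $Y$ of diameter at most $r$. We say that a cochain has \emph{level $j$ at $(\sigma,r)$} if it is defined at scale $r\ell^{-j}$ and is supported in
\[
E_j(\sigma,r)\df\big\{y:\ \dist(y,\sigma)<6^jr,\ \ h(y)>2^{-j}r\big\}.
\]
A cochain of level $j$ also has level $j+1$. Level $j$ at a face of $\sigma$ implies level $j$ at $\sigma$. Level $j$ at $(\sigma,r/2)$ implies level $j+1$ at $(\sigma,r)$.

\begin{lem}\label{lem:local}
Let $r$ and $\sigma$ be as above.
\begin{enumerate}
\item For each $x\in Y$ there is an $n$-cocycle $c$ of level $1$ at $(x,r)$ with $\tot c=1$ and $\|c\|\le\Lambda$.
\item Let $1\le j\le n+1$ and $1\le k\le n$. Let $c$ be a $k$-cocycle of level $j$ at $(\sigma,r)$, with $\tot c=0$ if $k=n$. Then $c=\cob b$ for a cochain $b$ of level $j+1$ at $(\sigma,r)$ with $\|b\|\le\Lambda\|c\|$.
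\item A $0$-cocycle of level $j$ at $(\sigma,r)$, with $1\le j\le n+2$, is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Write $s_j\df r\ell^{-j}$ and $S_j\df s_j/(8n)$. Then $(n+2)S_j\le s_j/4$, and $S_j\ge40s_{j+1}\log(4N)$ by~\eqref{eq:ell}.

For (1), choose $y$ with $|xy|\le r$ and $h(y)\ge r$. The cocycle $\beta^\flat$ of~\eqref{eq:flat}, at scale $S_0$, is supported in $E=\{y\}^{(n+1)S_0}$. The set $E^{S_0}$ lies within $r/4$ of $y$, hence in $E_1(x,r)$. So Lemma~\ref{lem:cramer}(2) applies.

For (2) and (3), let $x$ be an entry of $\sigma$, and put $r'\df(6^j+2)r$ and $a\df\frac34\,2^{-j}r$. The closure of $E_j(\sigma,r)$ is a compact subset of $V\df B(x,r')\cap\dom_a$. Hence $c^\sharp$ defines a class in $H^k_c(V)$. Let $V'\df B(x,3r')\cap\dom_a$. By Poincar\'e duality, the map $H^k_c(V)\to H^k_c(V')$ is identified with $H_{n-k}(V)\to H_{n-k}(V')$. By Lemma~\ref{lem:contr}, it vanishes if $k<n$, and for $k=n$ it vanishes on the classes with $\tot c=0$. For $k=0$, this means that $c=0$.

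For $k\ge1$, it means that $c^\sharp$ is the coboundary of a singular cochain $\beta$, defined on the simplices that lie in balls of radius $s_j/2$, which vanishes on all simplices missing some compact set $C\subset V'$. Geodesic simplices of dimension at most $n$ at scale $S_j$ lie in such balls. So $\cob\beta^\flat=c$ at scale $S_j$, and $\beta^\flat$ is supported in $E\df Y\cap C^{(n+1)S_j}$. Any $y\in E^{S_j}$ is within $s_j/4$ of $C$, and therefore
\[
|xy|<3r'+r\le6^{j+1}r,\qquad h(y)>a-s_j/4\ge2^{-j-1}r .
\]
Thus $E^{S_j}\subset E_{j+1}(\sigma,r)$, and Lemma~\ref{lem:cramer}(1) gives the required $b$.
\end{proof}

For $m\ge0$, put $r_m\df2^{-m}r_0$ and $\eps_m\df r_m\ell^{-n-2}/8$. Let $X_m$ be a maximal $\eps_m$-separated subset of $Y$. For $a\in X_m$, take a smooth radial cutoff that equals $1$ on $B(a,\eps_m)$, is supported in $B(a,2\eps_m)$, and has gradient at most $2/\eps_m$. Dividing by the sum of these cutoffs gives a partition of unity $\{\varphi^m_a\}$ on $Y$. By~\eqref{eq:count},
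\begin{equation}\label{eq:pou}
\sum_a|d\varphi^m_a|\le\frac{Kv}{\eps_m}\le\frac{\Lambda}{r_m}.
\end{equation}
Let $W_m$ be the associated Whitney map. It sends cochains of level at most $n+2$ at $(\sigma,r_m)$ to forms with compact support in $\dom$.

\begin{prop}\label{prop:thom}
For every $m\ge0$ there are a smooth closed $n$-form $\tau_m$ and a smooth $(n-1)$-form $\zeta_m$ on $Y\times Y$, both with compact support in $\{(x,y)\in Y\times\dom:|xy|\le Kr_m\}$, such that
\[
\tau_{m+1}-\tau_m=d\zeta_m,\qquad|\tau_m|\le\Lambda r_m^{-n},\qquad|\zeta_m|\le\Lambda r_m^{1-n},\qquad\int_{\{x\}\times Y}\tau_m=1\quad\forall\,x\in Y .
\]
\end{prop}

\begin{proof}
A \emph{double cochain} of degree $q$ is a family $T=(T^i)_{0\le i\le q}$, where $T^i$ assigns a $(q-i)$-cochain $T^i(\sigma)$ to each small $(i+1)$-tuple $\sigma$, and is alternating in $\sigma$. Let $\cob_1$ be the coboundary in $\sigma$, and $\cob_2$ the coboundary of the values. These operators commute. The total differential is
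\[
(\mathbf DT)^i\df\cob_1T^{i-1}+(-1)^i\cob_2T^i,
\]
where components out of range are zero. In the constructions below, we make a choice for one ordering of each set of distinct points, and extend by alternation.

\medskip\noindent
\textbf{Step 1: A bounded cocycle at each scale.} We construct a double cochain $T_m$ of degree $n$, on the tuples of diameter at most $r_m$, such that $\mathbf DT_m=0$ and $T^i_m(\sigma)$ has level $i+1$ at $(\sigma,r_m)$ and norm at most $\Lambda$.

Let $T^0_m(x)$ be given by Lemma~\ref{lem:local}(1). Suppose that the components up to $T_m^{i-1}$ have been defined. Then $\cob_1T_m^{i-1}(\sigma)$ has level $i$, and it is a cocycle because
\[
\cob_2\cob_1T_m^{i-1}=\pm\cob_1\cob_1T_m^{i-2}=0.
\]
For $i=1$ it equals $T^0_m(x_1)-T^0_m(x_0)$, so its value on the orientation class is zero. For $i\le n$, Lemma~\ref{lem:local}(2) therefore provides $T^i_m(\sigma)$ with $(\mathbf DT_m)^i=0$. For $i=n+1$, the equation holds by Lemma~\ref{lem:local}(3). Each of the $n$ steps costs one factor $\Lambda$.

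\medskip\noindent
\textbf{Step 2: Comparison of consecutive scales.} On the tuples of diameter at most $r_{m+1}$, let $J\df T_{m+1}-T_m$. Then $\mathbf DJ=0$, and $J^i(\sigma)$ has level $i+2$ at $(\sigma,r_m)$. We solve $\mathbf DU_m=J$, with $U^i_m(\sigma)$ of level $i+3$ and of norm at most $\Lambda$ for $0\le i\le n-1$.

Given the components up to $U_m^{i-1}$, the cochain $(J^i-\cob_1U_m^{i-1})(\sigma)$ has level $i+2$. It is a cocycle, by $\mathbf DJ=0$ and the preceding equation $(\mathbf DU_m)^{i-1}=J^{i-1}$. For $i=0$, its value on the orientation class is $1-1=0$. So Lemma~\ref{lem:local}(2) gives $U_m^i$ for $i\le n-1$, and Lemma~\ref{lem:local}(3) gives the last equation, for $i=n$.

\medskip\noindent
\textbf{Step 3: Passage to forms.} Let $\pr_1,\pr_2$ be the projections of $Y\times Y$, and put
\[
\mathbf W_mT\df\sum_i\sum_{\sigma\in X_m^{i+1}}\pr_1^*\varphi^m_\sigma\wedge\pr_2^*W_m\big(T^i(\sigma)\big).
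\]
Then $d\mathbf W_m=\mathbf W_m\mathbf D$. By~\eqref{eq:pou}, a double cochain of degree $q$ and norm at most $\Lambda$ is sent to a form of size at most $\Lambda r_m^{-q}$. Define $\tau_m\df\mathbf W_mT_m$. This form is closed and has the stated size and support. Only $T_m^0$ contributes to its restriction to $\{x\}\times Y$. By~\eqref{eq:whitney}, the integral of that restriction is $\sum_a\varphi^m_a(x)=1$.

By Step 2, $\mathbf W_mT_{m+1}-\tau_m=d\mathbf W_mU_m$. It remains to compare $\mathbf W_mT_{m+1}$ with $\tau_{m+1}$. The functions $(1-\lambda)\varphi^m_a$ and $\lambda\varphi^{m+1}_b$ together form a partition of unity on $[0,1]\times Y$. Use it in both factors of the formula for $\mathbf W$, with the same parameter $\lambda$, and apply the result to $T_{m+1}$. We obtain a closed $n$-form $\Theta$ on $[0,1]\times Y\times Y$, which restricts to $\mathbf W_mT_{m+1}$ at $\lambda=0$ and to $\tau_{m+1}$ at $\lambda=1$. Hence we may take
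\[
\zeta_m\df\mathbf W_mU_m+\int_0^1i_{\partial_\lambda}\Theta\,d\lambda .
\]
The absolute values of the $\lambda$-derivatives of the partition add up to $2$. Each term of $i_{\partial_\lambda}\Theta$ contains one such derivative and $n-1$ differentials in the space variables. So $|\zeta_m|\le\Lambda r_m^{1-n}$ by~\eqref{eq:pou}. The statement on the support follows from the levels of $T_{m+1}$ and $U_m$.
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{thm:link}.} Let $\Phi\df\pr_1^*\eta\wedge\pr_2^*\alpha$, and
\[
Q_m(\eta,\alpha)\df\int_{Y\times Y}\Phi\wedge\tau_m .
\]
We first show that $Q_m(\eta,\alpha)\to\int_Y\eta\wedge\alpha$. Extend $\alpha$ smoothly to $M$, and extend $\tau_m$ by zero to $Y\times M$. On the tube $\{(x,y)\in Y\times M:|xy|\le\frac12\}$, move $y$ to $x$ along the minimising geodesic. The homotopy formula gives
\[
\Phi=\pr_1^*(\eta\wedge\alpha)+d\Psi+\Psi',\qquad|\Psi|+|\Psi'|\le C|xy|,
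\]
where $C$ depends on the metric and on the forms, but not on $m$. For large $m$, the first term contributes exactly $\int_Y\eta\wedge\alpha$ to $Q_m$. By Stokes' theorem, the second contributes $\int_{\partial\dom\times M}\Psi\wedge\tau_m$. By~\eqref{eq:ahlfors}, $\int_Y|\tau_m(x,y)|\,dy\le\Lambda$ for every $x$. So the contributions of the last two terms are $O(r_m)$, which proves the convergence.

Next, we integrate $Q_{i+1}-Q_i=\int\Phi\wedge d\zeta_i$ by parts. There is no boundary term, since $\zeta_i$ vanishes near $Y\times\partial\dom$ and $\eta$ pulls back to zero on $\partial\dom$. As $d\Phi=\pm\pr_1^*\eta\wedge\pr_2^*d\alpha$, summation over $i\ge m$ gives
\begin{equation}\label{eq:tail}
\left|\int_Y\eta\wedge\alpha-Q_m(\eta,\alpha)\right|\le\Lambda\sum_{i\ge m}r_i^{1-n}\iint_{\{|xy|\le Kr_i\}}|\eta(x)|\,|d\alpha(y)|\,dx\,dy .
\end{equation}
For fixed $x\ne y$, the sum of $r_i^{1-n}$ over the indices with $Kr_i\ge|xy|$ is at most $K|xy|^{1-n}$. So it only remains to estimate $Q_0$.

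For reasons of degree, only $T_m^{p-1}$ contributes to $Q_m$. Thus
\begin{equation}\label{eq:Qm}
Q_m(\eta,\alpha)=\pm\int_Y\eta\wedge W_mb_m,\qquad b_m(\sigma)\df\int_Y\alpha\wedge W_m\big(T_m^{p-1}(\sigma)\big),
\end{equation}
where $b_m$ is a $(p-1)$-cochain at scale $r_m$. From $\mathbf DT_0=0$ and Stokes' theorem,
\[
\cob b_0(\sigma)=\pm\int_Y\alpha\wedge dW_0\big(T_0^p(\sigma)\big)=\pm\int_Yd\alpha\wedge W_0\big(T_0^p(\sigma)\big).
\]
Hence $\|\cob b_0\|\le\Lambda\|d\alpha\|_{L^1}$. Apply Lemma~\ref{lem:cramer}(1) with $E=Y$, $S=r_0$ and $s=r_0/\ell$. We get a cochain $b'$ with $\cob b'=\cob b_0$ and $\|b'\|\le\Lambda\|d\alpha\|_{L^1}$. The form $W_0(b_0-b')$ is closed and $\eta$ is relatively exact, so their product has integral zero. Therefore
\[
|Q_0(\eta,\alpha)|=\left|\int_Y\eta\wedge W_0b'\right|\le\Lambda\,\|\eta\|_{L^1}\|d\alpha\|_{L^1}.
\]
Together with~\eqref{eq:tail} for $m=0$, this proves the theorem. \qed

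\medskip\noindent
\textbf{Proof of Theorem~\ref{thm:main}.} Summing~\eqref{eq:ahlfors} over dyadic annuli gives
\[
\int_Y\min\{1,|xy|\}^{1-n}\,dy\le Kv,\qquad\forall\,x\in Y.
\]
By Schur's test, Theorem~\ref{thm:link} implies that $|\int_Y\eta\wedge\alpha|\le\Lambda\|\eta\|_{L^2}\|d\alpha\|_{L^2}$. Take $0\ne\alpha\in\mathcal E_1$ and $\eta=\star\alpha$. By~\eqref{eq:Ek},
\[
\|\alpha\|_{L^2}^2\le\Lambda\,\|\alpha\|_{L^2}\|d\alpha\|_{L^2}\le\Lambda\,\big(\ex{1}\big)^{1/2}\,\|\alpha\|_{L^2}^2,
\]
which is the required bound. \qed

\begin{remark}
Schur's test applies equally to any pair of dual exponents. Fix $q\in(1,\infty]$, and apply the Hahn--Banach theorem to the functional $\eta\mapsto\int_Y\eta\wedge\alpha$ on the relatively exact forms. It follows that every smooth exact form $\omega$ has a weak primitive $\theta$ with $\|\theta\|_{L^q}\le\Lambda R\,\|\omega\|_{L^q}$.
\end{remark}

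\section{Construction of exponentially small eigenvalues}\label{sec:small}

In this section, we prove Theorem~\ref{thm:small}. The idea is to stretch a flat $2$-torus exponentially in a badly approximable direction, so that it never collapses while the norm of a fixed cohomology class changes by an exponential factor. Let
\[
\Gamma\df\big\{(a+b\sqrt2,\,a-b\sqrt2):a,b\in\ZZ\big\}.
\]
Every non-zero $(x_1,x_2)\in\Gamma$ satisfies $|x_1|\,|x_2|\ge1$. On $(\RR/4\pi L\ZZ)\times(\RR^2/\Gamma)\times(\RR/\ZZ)^{n-3}$, consider
\[
g_L\df dt^2+e^{-2f(t)}dx_1^2+e^{2f(t)}dx_2^2+\sum_{i=1}^{n-3}dz_i^2,\qquad f(t)\df L\cos(t/L).
\]
The volume element is $dt\,dx\,dz$, so the volume is proportional to $L$. The curvature operator is diagonal in the coordinate planes, with entries $\pm f''-f'^2$, $f'^2$ and $0$. Since $|f'|,|f''|\le1$, the sectional curvature lies in $[-2,2]$.

On a slab $\{|t-t_0|\le1\}$, the metric is $e$-bi-Lipschitz to the flat product obtained by freezing $f$ at $t_0$. In that product, a non-zero vector of $\Gamma$ has squared length $e^{-2f}x_1^2+e^{2f}x_2^2\ge2$. Hence all unit balls of $g_L$ have volume at least $1/K$. A two-sided curvature bound and a lower bound on the volume of unit balls give a lower bound on the injectivity radius~\cite{CGT82}. So the injectivity radius is at least $1/K$.

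Choose a smooth function $u$ with $u(t+2\pi L)=-u(t)$, $|u'|\le2$, and $u=1$ on $\{|t|\le\pi L-1\}$. For $2\le p\le n-1$, set
\[
\alpha\df u(t)\,dx_1\wedge dz_1\wedge\dots\wedge dz_{p-2}.
\]
Then
\[
\star\alpha=\pm ue^{2f}\,dt\wedge dx_2\wedge dz_{p-1}\wedge\dots\wedge dz_{n-3}.
\]
Since $f$ has period $2\pi L$, the function $ue^{2f}$ has mean zero. So $\star\alpha$ is exact and $\alpha$ is coexact. We have $f\ge L-1$ on $\{|t|\le1\}$, and $f\le1-L$ on the support of $u'$. Therefore
\[
\ex{1}(g_L)\le\frac{\|d\alpha\|^2_{L^2}}{\|\alpha\|^2_{L^2}}=\frac{\int u'^2e^{2f}\,dt}{\int u^2e^{2f}\,dt}\le Ke^{-4L},
\]
which proves the theorem. \qed

\section{Two-sided bounds for the higher order eigenvalues}\label{sec:higher}

In this section, we prove Theorem~\ref{thm:weyl}, keeping the notation of Section~\ref{sec:main}. The lower bound comes from the fact that $Q_m$ has finite rank. For the upper bound, we extract test forms from the cocycles of Lemma~\ref{lem:local}(1).

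\medskip\noindent
\textbf{The lower bound.} By~\eqref{eq:count}, the number of tuples $\sigma\in X_m^p$ with $\varphi^m_\sigma\not\equiv0$ is at most $\Lambda_1r_m^{-n}$, where $\Lambda_1$ is a fixed quantity of the form $\Lambda$. If $k\le\Lambda_1r_0^{-n}$, the bound follows from Theorem~\ref{thm:main}. Otherwise, let $m$ be the largest integer with $k>\Lambda_1r_m^{-n}$. Then there is a non-zero $\alpha\in\mathcal E_k$ such that $\int_Y\star\alpha\wedge\varphi^m_\sigma=0$ for all $\sigma\in X_m^p$. By~\eqref{eq:Qm}, $Q_m(\star\alpha,\alpha)=0$. Applying Schur's test to each term of~\eqref{eq:tail}, we get
\[
\|\alpha\|_{L^2}^2\le\Lambda\sum_{i\ge m}r_i\,\|\alpha\|_{L^2}\|d\alpha\|_{L^2}\le\Lambda\,r_m\,\big(\ex{k}\big)^{1/2}\,\|\alpha\|_{L^2}^2 .
\]
Since $k\le2^n\Lambda_1r_m^{-n}$, it follows that $\ex{k}\ge\Lambda^{-1}k^{2/n}$.

\medskip\noindent
\textbf{The upper bound.} The set $Y$ contains a ball of radius $\frac12$, so $\vol(Y)\ge1/K$. By~\eqref{eq:ahlfors}, a maximal $14r_m$-separated subset of $Y$ has at least $1/(Kvr_m^n)$ points. We can therefore choose $r=r_m$ with $r^{-n}\le Kvk$, and points $x_1,\dots,x_k\in Y$ such that the balls $B_i\df B(x_i,7r)$ are disjoint. The following construction takes place inside these contractible balls, so $M$ need not be orientable.

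Let $c_i$ be the cocycle of Lemma~\ref{lem:local}(1) at $(x_i,r)$. By~\eqref{eq:whitney}, $\int W_mc_i=1$. The sum defining $W_mc_i$ has at most $\Lambda$ non-zero terms, and its coefficients are bounded by $\Lambda$. So there is a tuple $(a_0,\dots,a_n)$ in $X_m\cap E_1(x_i,r)$ for which the forms
\[
\theta_i\df\varphi^m_{a_0}\,d\varphi^m_{a_1}\wedge\dots\wedge d\varphi^m_{a_{p-1}},\qquad\eta_i\df d\varphi^m_{a_p}\wedge\dots\wedge d\varphi^m_{a_n}
\]
satisfy $|\int\theta_i\wedge\eta_i|\ge\Lambda^{-1}$. Both have compact support in $B_i\cap\dom$, and so does a primitive of $\eta_i$. In particular, $d\theta_i\ne0$. By~\eqref{eq:ahlfors} and~\eqref{eq:pou},
\[
\|d\theta_i\|_{L^2}^2\le\Lambda r^{n-2p},\qquad\|\eta_i\|_{L^2}^2\le\Lambda r^{2p-n-2}.
\]
Let $\omega=\sum\lambda_i\,d\theta_i$, and let $\theta$ be any primitive of $\omega$. The form $\theta-\sum\lambda_j\theta_j$ is closed, so $\int\theta\wedge\eta_i=\lambda_i\int\theta_i\wedge\eta_i$. The Cauchy--Schwarz inequality on each $B_i$ gives
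\[
\|\theta\|_{L^2}^2\ge\Lambda^{-1}r^{n-2p+2}\sum_i\lambda_i^2\ge\Lambda^{-1}r^2\,\|\omega\|_{L^2}^2 .
\]
By~\eqref{eq:minmax}, $\ex{k}\le\Lambda r^{-2}\le\Lambda k^{2/n}$. \qed

\section*{Appendix: Bounded primitives of cochains}

We prove Lemma~\ref{lem:cramer}. The nerve of a cover by $N$ balls may have about $N^{n+1}$ simplices of dimension $n$, and Cramer's rule on it would only give a bound exponential in that number. We first replace the nerve by a complex with at most $16N$ simplices, using the randomly weighted Voronoi partitions of~\cite{MPX13}.

\medskip\noindent
\textbf{A complex of linear size.} Let $Z\df Y\cap E^S$, and let $y_1,\dots,y_N$ be the centres of the given balls. Let $w_1,\dots,w_N$ be independent exponential random variables of mean $16s$, and put $f_i(x)\df w_i-|xy_i|$. Let $m_j$ be the number of indices $i$ such that
\[
f_i(y_j)\ge\max_lf_l(y_j)-4s .
\]
We claim that $\mathbb P(m_j>k)\le4^{-k}$. It suffices to consider $1\le k<N$. Condition on the set $I$ of indices of the $k$ largest values $f_i(y_j)$, and on all the $w_i$ with $i\notin I$. Let $f_*$ be the largest of the remaining values. By the memoryless property, the variables $f_i(y_j)-f_*$, $i\in I$, are then independent, and each is an exponential variable of mean $16s$ plus a non-negative constant. If $m_j>k$, all of them are at most $4s$. This has probability at most $(1-e^{-1/4})^k\le4^{-k}$, as claimed.

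Consequently $\mathbb E\,2^{m_j}\le\sum_{k\ge0}2^{k+1}4^{-k}=4$. By Markov's inequality and a union bound, each of the conditions
\[
\sum_j2^{m_j}\le16N,\qquad\max_iw_i\le16s\log(4N)
\]
fails with probability at most $\frac14$. Fix weights that satisfy both.

For $x\in Z$, let $\pi(x)$ be a centre $y_i$ that maximises $f_i(x)$. For $x\in Y\setminus Z$, put $\pi(x)\df x$. On $Z$ we have $\max_if_i\ge-s$, so $\pi$ moves points by at most $D\df s+16s\log(4N)$. By hypothesis, $2D+s\le S$. Thus, for a tuple $\sigma$ of diameter at most $s$, the set $\sigma\cup\pi(\sigma)$ has diameter at most $S$, and
\begin{equation}\label{eq:miss}\tag{A.1}
\sigma\cup\pi(\sigma)\text{ is disjoint from }E\text{ unless }\sigma\subset Z .
\end{equation}
Let $\mathcal K$ be the simplicial complex formed by the sets $\pi(\sigma)$, where $\sigma\subset Z$ has diameter at most $s$. Such a $\sigma$ lies within $2s$ of some $y_j$. Since the $f_i$ are $1$-Lipschitz, all the vertices of $\pi(\sigma)$ are among the centres counted by $m_j$. Hence $\mathcal K$ has at most $\sum_j2^{m_j}\le16N$ simplices.

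\medskip\noindent
\textbf{Transfer of cochains.} Let $e$ be a simplicial cochain on $\mathcal K$ supported in $E$. Define a cochain $\pi^*e$ at scale $s$ by $\pi^*e(\sigma)\df e(\pi\sigma)$ if $\sigma\subset Z$, and by $0$ otherwise. It is supported in $Z$. By~\eqref{eq:miss}, $\cob\pi^*e(\sigma)$ equals $\cob e(\pi\sigma)$ if $\sigma\subset Z$, and vanishes otherwise.

Let $c$ be a $k$-cocycle at scale $S$, with $1\le k\le n$, which vanishes on the tuples disjoint from $E$. At scale $s$, define
\[
Pc\df\Alt\Big((x_0,\dots,x_{k-1})\mapsto\sum_{i=0}^{k-1}(-1)^ic(\pi x_0,\dots,\pi x_i,x_i,\dots,x_{k-1})\Big).
\]
This cochain is supported in $Z$, by~\eqref{eq:miss}. The usual prism identity gives
\begin{equation}\label{eq:prism}\tag{A.2}
c-c\circ\pi=\cob Pc,\qquad\|Pc\|\le n\|c\| .
\end{equation}

\medskip\noindent
\textbf{Linear algebra.} Consider the matrix of $\cob$ acting on the cochains of $\mathcal K$ that are supported in $E$, in a degree at most $n$. It has at most $16N$ rows and columns. Each row has at most $n+2$ non-zero entries, all equal to $\pm1$. Its minors are therefore integers, and Hadamard's inequality bounds them by $(n+2)^{8N}$. Apply Cramer's rule to a non-singular square submatrix of maximal size. It shows that every vector $c$ in the range has a preimage of norm at most $e^{KN}\|c\|$. It also shows that the kernel is spanned by integer vectors of norm at most $e^{KN}$.

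To prove (1), let $c\df\cob b$. The restriction of $b$ to $\mathcal K$ shows that $c|_{\mathcal K}$ is in the range. So there is a cochain $e$ on $\mathcal K$, supported in $E$, with $\cob e=c|_{\mathcal K}$ and $\|e\|\le e^{KN}\|c\|$. By~\eqref{eq:miss}, $\cob\pi^*e=c\circ\pi$. In view of~\eqref{eq:prism}, the cochain $b'\df\pi^*e+Pc$ has the required properties.

To prove (2), write $c|_{\mathcal K}=\sum\lambda_ie_i$, where the $e_i$ are integer valued cocycles on $\mathcal K$, supported in $E$ and of norm at most $e^{KN}$. Each $\pi^*e_i$ is an integer valued cocycle supported in the compact set $Z\subset\dom$. By~\eqref{eq:miss} and~\eqref{eq:prism},
\[
\sum_i\lambda_i\tot{\pi^*e_i}=\tot{c\circ\pi}=\tot c\ne0 .
\]
Hence $\tot{\pi^*e_i}$ is a non-zero integer for some $i$, and we take $c'\df\pi^*e_i/\tot{\pi^*e_i}$. \qed

\end{document}
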